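\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\kk}{\mathbf k}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\q}{\mathfrak q}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathbf P}

\begin{document}

\title[The invariant derivations of a closed surface are free]{The Lie algebra
of symplectic invariant derivations of a closed surface is free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
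We prove that in every genus $g\geq 2$ the $\Sp(2g)$-invariant derivations of
the Lie algebra of a closed surface form a free Lie algebra, and that the same
holds for outer derivations.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The lower central series turns the fundamental group of a closed oriented
surface of genus $g$ into a graded Lie algebra $\p$, with $2g$ generators and
one quadratic relation \cite{Lab}. The Johnson homomorphisms turn mapping
classes into derivations of $\p$. If the surface has a base point they take
their values in the Lie algebra $\h_{g,*}$ of derivations of positive degree. If
it has none, they take their values in the quotient $\h_g$ by the inner
derivations. A third Lie algebra $\h_{g,1}$ corresponds to a surface with one
boundary component. We refer to \cite{Mor} for a survey.

The symplectic group acts on these Lie algebras, and the invariants form Lie
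subalgebras $\h_g^{\Sp}$, $\h_{g,*}^{\Sp}$ and $\h_{g,1}^{\Sp}$. They are of
arithmetic interest. As predicted by Oda and proved by Nakamura \cite{Nak} and
Matsumoto \cite{Mat}, the absolute Galois group of $\mathbb Q$ gives rise to
invariant derivations which do not come from mapping classes. By theorems of
Takao \cite{Tak} and Brown \cite{Bro} this Galois contribution is a free Lie
algebra, but it is only a subquotient of the invariants.

The problem of finding the structure of the whole Lie algebra of invariants was
taken up by Morita, Sakasai and Suzuki in \cite{MSS}. They computed dimensions
up to degree 20, found an orthogonal decomposition and constraints on brackets,
and gave a complete description up to degree 6. For an associative analogue in
infinite genus, Kawazumi and Kuno \cite{KK} expressed the bracket by means of
chord diagrams and computed the centre. To our knowledge the isomorphism types of
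$\h_g^{\Sp}$ and $\h_{g,*}^{\Sp}$ have remained unknown in every genus
$g\geq 2$, and also in the stable range.

\medskip

We settle this problem for closed surfaces: \emph{for all $g\geq 2$ the Lie
algebras $\h_g^{\Sp}$ and $\h_{g,*}^{\Sp}$ are free} (Corollaries \ref{closed}
and \ref{pointed}). No stability assumption is needed, and the number of
generators in each degree can be read off from the dimensions. The third Lie
algebra has a centre and is not free; we do not determine it. The proof goes
through a Lie algebra $\C$ of chord diagrams which contains $\h_g^{\Sp}$. We
introduce a weight on diagrams and show that the terms of lowest weight in a
bracket obey a unique factorization property. The homology of $\C$ is then
controlled by simplicial complexes of forests, which are highly connected.

Freeness was proved by means of extremal terms and unique factorization by
Bergeron and Livernet \cite{BL} for the pre-Lie operad, and by means of a
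filtration of the Chevalley--Eilenberg complex by Chapoton \cite{Cha} for free
pre-Lie algebras. We use both techniques. The passage to a fixed genus rests on
a basis of invariant tensors due to Rubey and Westbury \cite{RW}.

\section{Invariant derivations and chord diagrams}

The ground field $\kk$ has characteristic zero and $g\geq 2$ is fixed. We write
$\Sp$ for the symplectic group of rank $g$. All our representations of $\Sp$ are
semisimple, so taking invariants is exact. We use without further comment the
following standard facts. A subalgebra of a free Lie algebra is free (the
Shirshov--Witt theorem \cite{Reu}). A positively graded Lie algebra $L$ is free
if and only if $H_2(L)=0$. A positively graded $L$-module $M$ is free over $U(L)$
if and only if $H_1(L;M)=0$.

\begin{defi}
Let $H$ have basis $a_1,b_1,\ldots,a_g,b_g$ and the symplectic form for which
$\langle b_i,a_j\rangle=\delta_{ij}$ and
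$\langle a_i,a_j\rangle=\langle b_i,b_j\rangle=0$. Let $T$ be the tensor algebra
on $H$, let $\mathrm{Lie}(H)\subset T$ be the free Lie algebra, and set
$$\omega=\sum_i(a_ib_i-b_ia_i),\qquad \p=\mathrm{Lie}(H)/(\omega),\qquad
A=T/(\omega)=U(\p).$$
We denote by $\h_{g,*}$ the Lie algebra spanned by the homogeneous derivations
of $\p$ of positive degree, and by $\h_g$ its quotient by the inner derivations.
(Adding $\mathfrak{sp}(H)$ in degree zero, as in \cite{MSS}, does not change the
invariants.)
\end{defi}

Let $|T|=T/[T,T]$ be the space of cyclic words, and let $J\subset |T|$ be the
image of the ideal $(\omega)$, so that $|A|=|T|/J$. A cyclic word
$f=|x_1\cdots x_p|$ defines a derivation $X_f$ of $T$ by
$$X_f(y)=\sum_i\langle x_i,y\rangle\,x_{i+1}\cdots x_px_1\cdots x_{i-1}
\qquad (y\in H).$$
By Kontsevich \cite{Kon}, the map $f\mapsto X_f$ is a Lie algebra isomorphism
from $|T|_{\geq 3}$, with the bracket $[f,h]=X_f(h)$, onto the derivations of
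$T$ of positive degree that kill $\omega$. The next statement is a simple case
of noncommutative Hamiltonian reduction, see \cite{CEG}.

\begin{prop}\label{embed}
Let $f\in|T|_{\geq 3}$. The derivation of $A$ induced by $X_f$ is inner if and
only if $f\in J$; for $f=|u\omega|$ it is $\ad u$. The extension to $A$ of any
element of $\h_{g,*}$ is induced by some $X_f$. This defines an equivariant
embedding of graded Lie algebras $\h_g\to|A|_{\geq 3}$.
\end{prop}

\begin{proof}
If $f=|u\omega|$, the letters of $u$ contribute to $X_f(y)$ an element of
$(\omega)$, and the letters of $\omega$ contribute $uy-yu$. Conversely, for $f$
homogeneous of length $p$ one has
$$-pf=\sum_i\big|a_iX_f(b_i)-b_iX_f(a_i)\big|.$$
If $X_f(y)\equiv[u,y]$ modulo $(\omega)$, the right-hand side is congruent to
$-2|u\omega|$ modulo $J$, whence $f\in J$. So $|A|_{\geq 3}$ is a Lie subalgebra
of the outer derivations of $A$.

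Lift $\delta\in\h_{g,*}$ to a derivation $X$ of $\mathrm{Lie}(H)$ of positive
degree. Then $X(\omega)$ lies in the Lie ideal $(\omega)$ and has no quadratic
part, so $X(\omega)=\sum_i([a_i,u_i]+[v_i,b_i])$ with $u_i,v_i\in(\omega)$.
Subtracting $v_i$ from $X(a_i)$ and $u_i$ from $X(b_i)$ gives a lift which kills
$\omega$, hence is of the form $X_f$. Finally, symmetrization provides a
projection $\pi:A\to\p$ of adjoint $\p$-modules. If $\delta$ extends to $\ad u$,
then $\delta(x)=\pi[u,x]=[\pi u,x]$ for $x\in\p$, and $\delta$ is inner.
\end{proof}

\begin{defi}
A {\sl diagram} is a non-empty finite cyclically ordered set partitioned into
pairs. The pairs are the {\sl chords} and their elements are the {\sl ends}. A
{\sl based} diagram has one more point $*$, which belongs to no chord. Unless
otherwise stated a diagram may be based or not. We write a diagram as a cyclic
word in which each chord appears twice, for instance $1212$.

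Two chords {\sl cross} if their ends alternate. The {\sl components} of a
diagram are the sets of ends of the connected components of its crossing graph,
together with $\{*\}$ in the based case. A chord is {\sl short} if its ends are
neighbours in the cyclic order. A diagram is {\sl admissible} if it has no short
chord and no $g+1$ pairwise crossing chords.

An {\sl orientation} of a diagram with set of ends $E$ is a non-zero element of
$\det E$, the top exterior power of $\kk^E$.
\end{defi}

Direct every chord of a based diagram. The product of the elements
$\text{tail}\wedge\text{head}$ is an orientation. Reading the ends from $*$ and
placing a copy of $\omega$ on each directed chord gives a tensor in $T^{\Sp}$.
Reversing a chord changes the sign of both. Thus an oriented based diagram
defines an element of $T^{\Sp}$, and an oriented unbased diagram defines an
element of $|T|^{\Sp}$.

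\begin{theo}[Rubey and Westbury \cite{RW}]\label{basis}
The tensors of the based diagrams with $n$ chords, no $g+1$ of which cross
pairwise, form a basis of $(H^{\otimes 2n})^{\Sp}$. Here one takes one oriented
diagram in each isomorphism class.
\end{theo}

Let $D$ and $D'$ be diagrams, not both based, with ends $e$ and $f$. Let
$\bar e$ and $\bar f$ be the other ends of their chords. The {\sl gluing}
$D\circ_{e,f}D'$ consists of the points of $D-e$, read from $e$, followed by the
points of $D'-f$, read from $f$. The chords of $e$ and $f$ are replaced by the
single chord $\{\bar e,\bar f\}$. For instance, gluing two copies of $1212$
gives $131232$. Orientations $\alpha\wedge e$ of $D$ and $f\wedge\beta$ of $D'$
induce the orientation $\alpha\wedge\beta$; exchanging $D$ and $D'$ changes its
sign. This is the amalgamation of \cite{KK}. It is immediate that
\begin{equation}\label{wedge}
\parbox{0.8\textwidth}{the crossing graph of $D\circ_{e,f}D'$ is the disjoint
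union of those of $D$ and $D'$, with the chords of $e$ and $f$ identified.}
\end{equation}
So gluing merges the components of $e$ and $f$ and leaves the others alone.
Gluing creates no short chord: the new chord can only be short if the chord of
$e$ is short. Together with \eqref{wedge}, this shows that a gluing of
admissible diagrams is admissible.

Let $\C$ be the vector space spanned by the oriented admissible unbased
diagrams, modulo isomorphisms and linearity in the orientation. (A diagram with
an automorphism which is odd on its ends is zero in $\C$.) Let $R_+$ be defined
in the same way with based diagrams. The {\sl degree} of an unbased diagram is
its number of ends minus two. An admissible diagram has at least two chords, so
$\C$ is positively graded.

\begin{prop}\label{model}
One has $\C\cong|A|_{\geq 3}^{\Sp}$ and $R_+\cong A_+^{\Sp}$, where $A_+$ is the
augmentation ideal. The bracket of $\C$ and the action $X_D(D')$ of $\C$ on
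$R_+$ are both given by
\begin{equation}\label{bracket}
[D,D']=\sum_{e,f}D\circ_{e,f}D',
\end{equation}
where $e$ runs over the ends of $D$ and $f$ over the ends of $D'$.
\end{prop}

\begin{proof}
An invariant element of $H^{\otimes i}\otimes\omega\otimes H^{\otimes j}$ is
obtained by inserting $\omega$ into an invariant tensor. Inserting a short chord
creates no crossing. Hence $(\omega)^{\Sp}$ is spanned by the elements of the
basis of Theorem \ref{basis} that have a short chord, which gives the statement
on $R_+$. Rotation permutes this basis up to signs. Passing to coinvariants
under rotation gives a description of $|T|^{\Sp}$ by unbased diagrams, in which
$J^{\Sp}$ is spanned by those having a short chord. This gives the statement on
$\C$. Contracting the second factor of one copy of $\omega$ with the first
factor of another gives $\omega$, and \eqref{bracket} follows from the
definition of $X_f$.
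\end{proof}

The product of $R=\kk\oplus R_+=A^{\Sp}$ is the concatenation of based diagrams.
So $R$ is the free associative algebra on the {\sl indecomposable} admissible
based diagrams, namely those in which the two neighbours of $*$ lie in the same
component. They form a basis of the $\C$-module
$$\M=R_+/R_+^2 .$$

\section{A weight on chord diagrams}

A diagram can be written as a gluing in many ways which are not compatible with
one another. We define a weight for which the terms of lowest weight in
\eqref{bracket} are free of this defect. All diagrams in this section have at
least three points.

\begin{defi}
An end is {\sl clean} if it lies in the same component as its two neighbours. A
{\sl cut} of a diagram is a partition of its points into two arcs, called the
{\sl sides}, such that each side has at least two points and exactly one chord
joins the two sides. The first and last points of the sides are the four
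{\sl border points}. A cut is {\sl clean} if its border points lie in one
component. The {\sl weight} $w(D)$ is the number of cuts of $D$ that are not
clean. An admissible diagram is {\sl prime} if it has no clean cut.
\end{defi}

For instance $1212$ has no cut, and $131232$ has the single cut $131\,|\,232$,
which is clean. The diagram $12123434$ has four clean ends and four cuts. None
of these cuts is clean, so it is prime of weight $4$.

\begin{lem}\label{four}
An admissible diagram has at least four clean ends if it is unbased, and at
least two if it is based.
\end{lem}

\begin{proof}
If there is one component, the diagram is unbased and all its ends, at least
four, are clean. Suppose there are several. Draw the chords in a disk. The chords
of a component form a connected set, disjoint from the other chords. So for any
component $K$, each maximal arc disjoint from $K$ is a union of components. It
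follows that an arc which is minimal among the non-empty arcs that are unions of
components is a single component. Hence, given any component, there is another
one which is an arc. Thus at least two components are arcs. Such an arc, unless
it is $\{*\}$, has at least four ends because no chord is short. All of them but
the first and the last are clean.
\end{proof}

We call the cut of $D\circ_{e,f}D'$ with sides $D-e$ and $D'-f$ the {\sl seam}.

\begin{prop}\label{weight}
Let $Z=D\circ_{e,f}D'$. The seam is clean if and only if $e$ and $f$ are clean.
One has
$$w(Z)\geq w(D)+w(D'),$$
with equality if and only if $e$ and $f$ are clean. In that case the clean ends
of $Z$ are the clean ends of $D$ and $D'$ other than $e$ and $f$, and the clean
cuts of $Z$ are those of $D$, those of $D'$ and the seam.
\end{prop}

\begin{proof}
By \eqref{wedge}, two points of $D-e$ are in the same component of $Z$ if and
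only if they are in the same component of $D$, and likewise for $D'$. A point of
$D-e$ and a point of $D'-f$ are in the same component of $Z$ if and only if they
lie in the components of $e$ and of $f$ respectively. The border points of the
seam are the neighbours of $e$ and of $f$, which proves the first claim.

A cut of $D$ has one side not containing $e$, and this is also a side of a cut
of $Z$. We obtain in this way all the cuts of $Z$ having a side properly
contained in $D-e$. The two cuts have the same border points, except that $e$
may be replaced by a neighbour of $f$. So if the cut of $Z$ is clean then the cut
of $D$ is clean, and the converse holds when $f$ is clean. The same applies to
$D'$. All these cuts are distinct from each other and from the seam. This proves
the inequality, and shows that it is strict unless $e$ and $f$ are clean.

Assume now that $e$ and $f$ are clean. Any further cut of $Z$ would split each
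of $D-e$ and $D'-f$ into two non-empty intervals. Let $I$ be the interval of
$D-e$ which does not contain $\bar e$. It contains a neighbour of $e$, which is
in the component of $\bar e$. So $I$ is not a union of components of $D$, and
some chord of $D$ has exactly one end in $I$. This is not the chord of $e$, so it
joins the two intervals of $D-e$. There is likewise a chord joining the two
intervals of $D'-f$. Two chords then join the two sides, a contradiction. The
equality and the list of clean cuts follow. Finally, an end of $D-e$ has the
same neighbours in $D$ and in $Z$, except that $e$ is replaced by a neighbour of
$f$. This gives the list of clean ends.
\end{proof}

\begin{defi}\label{forest}
Let $(S_v)_{v\in V}$ be a finite collection of disjoint finite sets, whose
elements we call {\sl slots}. An {\sl edge} is a pair $st$ of slots $s\in S_u$
and $t\in S_v$ with $u\neq v$; we think of it as joining $u$ to $v$. The
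{\sl complex of forests} $\Delta$ is the simplicial complex whose faces are the
sets of pairwise disjoint edges that form a forest on $V$. Two edges joining the
same two elements of $V$ count as a cycle.
\end{defi}

A {\sl family} is a non-empty finite collection of disjoint admissible diagrams,
at most one of which is based; the based one is required to be indecomposable.
Let $\PP=(P_v)_{v\in V}$ be a family of prime diagrams. Let $S_v$ be the set of
clean ends of $P_v$, and let $\Delta(\PP)$ be the corresponding complex of
forests. For a face $\varphi$, we write $\PP/\varphi$ for the result of gluing
along all the edges of $\varphi$, in any order. It has one diagram for each tree
of the forest. A clean end is not a neighbour of $*$, so by \eqref{wedge} a
gluing at clean ends is indecomposable if and only if its based factor is. In
particular $\PP/\varphi$ is a family.

\begin{theo}\label{factor}
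Every family is isomorphic to some $\PP/\varphi$. The isomorphisms
$(\PP,\varphi)\to(\PP',\varphi')$ correspond bijectively, by restriction, to the
isomorphisms $\PP/\varphi\to\PP'/\varphi'$. The clean ends of $\PP/\varphi$ are
the slots not used by $\varphi$.
\end{theo}

\begin{proof}
A clean cut of an admissible diagram $Z$ exhibits it canonically as
$D\circ_{e,f}D'$: add one point to each side and join it to the end of the
severed chord. The ends $e$ and $f$ are clean by Proposition \ref{weight}. By
\eqref{wedge}, $D$ has no $g+1$ pairwise crossing chords. A short chord of $D$
not containing $e$ would be short in $Z$. If the chord of $e$ were short it would
be a component on its own, and $e$, having two distinct neighbours, would not be
clean. So $D$ is admissible, and so is $D'$. Existence follows from Proposition
\ref{weight} by induction on the number of clean cuts.

The same proposition gives the last claim, and shows that the clean cuts of
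$\PP/\varphi$ correspond bijectively to the edges of $\varphi$. Cutting along
the one attached to $\varepsilon$ recovers $\PP/(\varphi-\varepsilon)$ together
with the pair $\varepsilon$. An isomorphism $\PP/\varphi\to\PP'/\varphi'$ sends
this cut to the cut attached to some edge $\varepsilon'$. It therefore extends
uniquely to an isomorphism
$\PP/(\varphi-\varepsilon)\to\PP'/(\varphi'-\varepsilon')$ taking $\varepsilon$
to $\varepsilon'$. We conclude by induction on the number of edges.
\end{proof}

\section{The Lie algebras of invariant derivations are free}

We first show that $\C$ is free. The link with derivations is then provided by
Proposition \ref{embed}. We need the following connectivity statement. Its proof
uses links and deletions, in the manner familiar for chessboard complexes
\cite{Zie}.

\begin{lem}\label{acyclic}
In Definition \ref{forest}, let $m=|V|\geq 1$. Assume that every $S_v$ has at
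least four slots, with at most one exception, which has at least two. Then
$\widetilde H_i(\Delta;\kk)=0$ for $i\leq m-3$.
\end{lem}

\begin{proof}
Call a simplicial complex {\sl $m$-good} if its reduced homology vanishes in
degrees $\leq m-3$. Every complex is $1$-good. If the link of a vertex
$\varepsilon$ is $(m-1)$-good and the complex obtained by deleting $\varepsilon$
is $m$-good, then the complex is $m$-good, by the Mayer--Vietoris sequence. The
link in $\Delta$ of an edge joining $u$ to $v$ is the complex of forests obtained
by merging $u$ and $v$ and discarding the two slots of the edge.

Given $u\neq v$ and slots $s\in S_u$, $t\in S_v$, let $\Delta^{st}$ be obtained
from $\Delta$ by deleting all the edges that contain $s$ or $t$, except $st$
itself. We prove the following two statements together by induction on $m$.
\begin{itemize}
\item[(a)] Under the hypothesis of the lemma, $\Delta$ is $m$-good.
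\item[(b)] If $|S_z|\geq 4$ for all $z\neq u$, then $\Delta^{st}$ is $m$-good.
\end{itemize}
There is nothing to prove for $m=1$. Let $m\geq 2$.

For (b) we use a second induction, on $|S_u|$. If $S_u=\{s\}$ then $\Delta^{st}$
is a cone with apex $st$. Otherwise choose $x\in S_u-s$ and delete the edges
$xy$ one at a time. No face contains two of them, so earlier deletions do not
affect the links. Let $y\in S_z$. If $z\neq v$, the link of $xy$ is a complex of
type (b), with $u$ and $z$ merged. If $z=v$, the edge $st$ would close a cycle,
so the link is the complex of forests with $u$ and $v$ merged and $s,t,x,y$
discarded. The merged set has at least $|S_v|-2\geq 2$ slots, so this link is of
type (a). In both cases the link is $(m-1)$-good. What remains after the
deletions is $\Delta^{st}$ with the slot $x$ discarded, which is $m$-good.

For (a), choose $u$ with $|S_u|$ minimal, $v\neq u$, and slots $s\in S_u$ and
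$t\in S_v$. First delete the edges $ty$ with $y\neq s$. In the link of such an
edge the merged set has at least $4+2-2=4$ slots, so the link is of type (a).
Next delete the edges $sy$ with $y\neq t$, say $y\in S_z$. The only edge left at
$t$ is $st$, so the link of $sy$ is the complex of forests with $u$ and $z$
merged and $s,y,t$ discarded. If $z=v$, the merged set has at least three slots.
If $z\neq v$, it has at least four, and $v$ keeps at least three. So these links
are of type (a) as well, and all the links are $(m-1)$-good. What remains is
$\Delta^{st}$, which is $m$-good by (b).
\end{proof}

\begin{theo}\label{free}
The Lie algebra $\C$ is free, and $\M$ is a free $U(\C)$-module.
\end{theo}

\begin{proof}
Consider the Chevalley--Eilenberg complex
$$K_p=\Lambda^p\C\oplus(\Lambda^{p-1}\C\otimes\M),$$
which we regard as a subcomplex of that of $\C\ltimes\M$. Its homology is
$H_p(\C)\oplus H_{p-1}(\C;\M)$. It is enough to prove that this vanishes for
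$p\geq 2$.

The space $K_p$ is the direct sum, over the isomorphism classes of families
$(D_i)_{i\in I}$ with $|I|=p$, of the coinvariants of $\det I\otimes\det E$
under the automorphisms of the family. Here $E$ is the set of all ends. The
differential is the sum of all gluings of two ends belonging to different
diagrams, terms with a decomposable based diagram being omitted. It preserves
$|E|-2p$, so $K$ is a direct sum of finite-dimensional complexes. By Proposition
\ref{weight}, the families of total weight at least $j$ span a subcomplex, and
the differential of the associated graded complex $\mathrm{gr}\,K$ retains
exactly the gluings of two clean ends. It suffices to show that
$\mathrm{gr}\,K$ is exact in degrees $p\geq 2$.

Let $\PP=(P_v)_{v\in V}$ be a family of $m$ prime diagrams, with set of ends
$S$. For a face $\varphi$ of $\Delta(\PP)$, let $W(\varphi)$ be the line
$\det I\otimes\det E$ of the family $\PP/\varphi$. By Theorem \ref{factor},
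\begin{equation}\label{split}
\mathrm{gr}\,K=\bigoplus_{[\PP]}K(\PP)_{\Aut\PP},\qquad
K(\PP)=\bigoplus_{\varphi\in\Delta(\PP)}W(\varphi).
\end{equation}
Here $W(\varphi)$ is in degree $p=m-|\varphi|$, and the differential of $K(\PP)$
adds an edge to $\varphi$ in all possible ways.

Let us check the signs. Send each tree of $\varphi$ to the sum of its vertices in
$\kk^V$. This makes $W(\varphi)$ a line in
$\Lambda(\kk^V)\otimes\Lambda(\kk^S)$. Write $\iota$ for contraction with the
dual basis vectors. For an edge $\varepsilon=ef$ with $e\in S_u$ and $f\in S_v$,
set
$$\partial_\varepsilon=(\iota_u-\iota_v)\otimes\iota_f\iota_e .$$
This does not depend on the order of $e$ and $f$. If $\xi$ and $\xi'$ are the
trees of $u$ and $v$, and $\xi\neq\xi'$, the first factor sends $\xi\wedge\xi'$
to $\xi+\xi'$. The second sends $\alpha\wedge e\wedge f\wedge\beta$ to
$\alpha\wedge\beta$. So $\partial_\varepsilon$ is the term of the
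Chevalley--Eilenberg differential which glues $e$ to $f$. It vanishes on
$W(\varphi)$ when $\varepsilon$ closes a cycle or meets an edge of $\varphi$.
The operators $\partial_\varepsilon$ anticommute, since their first factors
anticommute and their second factors commute. For a generator $\theta$ of
$W(\emptyset)$, the map
$$\varepsilon_1\wedge\cdots\wedge\varepsilon_r\longmapsto
\partial_{\varepsilon_1}\cdots\partial_{\varepsilon_r}\theta$$
is therefore an isomorphism from the augmented simplicial cochain complex of
$\Delta(\PP)$ onto $K(\PP)$. Consequently
$$H_p(K(\PP))\cong\widetilde H^{\,m-p-1}(\Delta(\PP);\kk).$$
At most one $P_v$ is based, so by Lemmas \ref{four} and \ref{acyclic} this group
is zero for $p\geq 2$. Coinvariants under a finite group are exact in
characteristic zero, and \eqref{split} finishes the proof.
\end{proof}

\begin{coro}\label{closed}
For every $g\geq 2$ the Lie algebra $\h_g^{\Sp}$ is free.
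\end{coro}

\begin{proof}
By Propositions \ref{embed} and \ref{model} it is a Lie subalgebra of $\C$.
\end{proof}

\begin{coro}\label{pointed}
For every $g\geq 2$ the Lie algebra $\h_{g,*}^{\Sp}$ is free.
\end{coro}

\begin{proof}
Set $\q=\h_g^{\Sp}$ and $\n=\p^{\Sp}$. By Lazard elimination \cite{Reu}, the
ideal of $\mathrm{Lie}(H)$ generated by the basis vectors $x\neq a_1$ is free on
the elements $(\ad a_1)^jx$, $j\geq 0$. The relations $(\ad a_1)^j\omega=0$
express the generators $(\ad a_1)^{j+1}b_1$ in terms of those with $x\neq b_1$.
So the image of this ideal in $\p$ is a free Lie algebra of infinite rank. It
contains $\n$. Hence $\n$ is free and meets the centre of $\p$ trivially, and we
have an exact sequence
$$0\longrightarrow\n\longrightarrow\h_{g,*}^{\Sp}\longrightarrow\q
\longrightarrow 0 .$$
As $\q$ is free we may choose a graded splitting, through which $\q$ acts on
$\p$, on $A$ and on $R$. As $\n$ and $\q$ are both free, the Hochschild--Serre
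spectral sequence reduces the vanishing of $H_2(\h_{g,*}^{\Sp})$ to that of
$H_1(\q;\n/[\n,\n])$.

We claim that $\M$ is a free $U(\q)$-module. By Proposition \ref{embed}, an
element of $\q$ acts on $A$ as $X_f$, where $f$ can be chosen invariant. Write
$f=f_0+|u\omega|$ with $f_0$ a combination of admissible diagrams and $u$
invariant of positive degree. The second term acts as $\ad u$, which is zero on
$\M=R_+/R_+^2$. So $\q$ acts on $\M$ through its embedding in $\C$. The claim
follows from Theorem \ref{free}, since $U(\C)$ is free over $U(\q)$.

Now let $N=R_+/\n R_+$ and $B=R/\n R$. The left $R$-module $R_+$ is free on the
indecomposable diagrams, so $N=B\otimes\M$ as a vector space. The subspaces
$B_{\geq j}\otimes\M$ are the images of $R_{\geq j}R_+$. They are
$\q$-submodules, and this filtration is finite in each degree. Since $\q$ raises
degrees, the successive quotients are the modules $B_j\otimes\M$ with $\q$ acting
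on the second factor only. They are free, so $H_1(\q;N)=0$.

By the Poincar\'e--Birkhoff--Witt theorem, $A$ is a free left $U(\n)$-module on a
homogeneous basis containing $1$. Hence
$\n\cap\n A_+=\n\cap U(\n)_+^2=[\n,\n]$, and $\n/[\n,\n]$ is a $\q$-submodule of
$N$. The functor $H_2(\q;-)$ is zero because $\q$ is free. So
$H_1(\q;\n/[\n,\n])$ injects into $H_1(\q;N)=0$.
\end{proof}

\begin{rem}
It follows that the invariant part of the image of the Johnson homomorphism of a
closed surface, with or without base point, is a free Lie algebra. It also
follows that any two linearly independent elements of $\h_g^{\Sp}$ or of
$\h_{g,*}^{\Sp}$ generate a free Lie algebra of rank two. In particular they
never commute.
\end{rem}

\begin{rem}
Let $d_j$ be the dimension of $\h_g^{\Sp}$ in degree $j$ and let $\beta_j$ be
its number of free generators of degree $j$. The enveloping algebra is a tensor
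algebra, so that
$$\sum_{j\geq 1}\beta_jx^j=1-\prod_{j\geq 1}(1-x^j)^{d_j},$$
and the same formula holds for $\h_{g,*}^{\Sp}$. The character computations of
\cite{MSS} thus determine both Lie algebras up to isomorphism. For large $g$ the
first generators are in degree $6$: there are two for $\h_g^{\Sp}$ and three for
$\h_{g,*}^{\Sp}$.
\end{rem}

\begin{rem}
The Lie algebra $\h_{g,1}$ consists of the derivations of $\mathrm{Lie}(H)$ of
positive degree that kill $\omega$. Its invariant part is not free, since it has
dimension greater than one and $\ad\omega$ is central. By Corollary
\ref{pointed} the surjection $\h_{g,1}^{\Sp}\to\h_{g,*}^{\Sp}$ has a section
which is a morphism of Lie algebras. Our method does not decide whether
$\h_{g,1}^{\Sp}/\kk\ad\omega$ is free, because Lemma \ref{four} fails when short
chords are allowed.
\end{rem}

\end{document}
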